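\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fL}{\mathfrak L}
\newcommand{\Mb}{\overline M{}'}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\Ob}{\mathrm{Ob}}
\newcommand{\ob}{\operatorname{ob}}
\newcommand{\At}{\operatorname{At}}
\newcommand{\Ch}{\operatorname{Ch}}
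\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dlog}{d\log}
\title{The GW/PT correspondence for Calabi--Yau threefolds\\ modulo rational equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\hfill
\begin{minipage}{0.66\textwidth}
\small\raggedright\itshape
It would be very interesting to understand the geometric origin of the
Gromov-Witten / Pandharipande-Thomas correspondence. As such one may ask for
the most general framework in which it holds.
\par\smallskip
{\upshape\raggedleft G.~Oberdieck,~\cite{Ob}\par}
\end{minipage}
\bigskip

\begin{abstract}
Let $X$ be a projective Calabi--Yau threefold. We prove that the
Gromov--Witten/Pandharipande--Thomas correspondence for $X$ holds for the
virtual classes themselves, in the \textit{Chow group of zero-cycles} of the
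Chow variety of $X$. This lifts Pardon's theorem from homology to rational
equivalence. It settles Oberdieck's Chow-theoretic conjecture for Calabi--Yau
threefolds with primary insertions.

The proof attaches a conic Lagrangian cycle to every moduli space of stable
maps to $X$. It follows that Gromov--Witten theory has a Behrend function: the
invariants of $X$ are weighted Euler characteristics of the Chow variety, and
the correspondence holds \textit{at each $1$-cycle separately}.
\end{abstract}

\section{Introduction}

\subsection{Curve counts as algebraic cycles}

\subsubsection{}
Let $X$ be a smooth complex projective threefold with trivial canonical bundle.
Curves on $X$ can be counted by stable maps or by stable pairs. In both cases
the moduli space carries a virtual class, which is a zero-cycle modulo rational
equivalence, and the invariant is its degree. The MNOP conjecture
\cite{MNOP,PT} says that the two generating series of degrees agree after a
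change of variable.

Taking the degree discards most of a zero-cycle. Both moduli spaces map to the
Chow variety $Z$ of $X$, and the rational Chow group $A_0(Z)$ can be very large.
It is infinite-dimensional, for instance, if $Z$ is smooth and carries a nonzero
holomorphic form of positive degree. One may therefore ask whether the two series
of \textit{cycles} agree.

\subsubsection{}
Maulik, Oblomkov, Okounkov and Pandharipande \cite[\S4.2]{MOOP} conjectured a
correspondence in the \textit{homology} of $Z$, and proved it for toric
threefolds. Pandharipande and Pixton \cite{PP} proved the numerical conjecture
for Calabi--Yau complete intersections in products of projective spaces. Pardon
\cite{Pardon} proved the homological statement for all threefolds with nef
anticanonical bundle. He reduces it, following a strategy of Ionel and Parker
\cite{IP}, to the calculations for local curves in \cite{BP,OP}. For a
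Calabi--Yau threefold, the homological statement compares one number for each
connected component of $Z$.

Oberdieck \cite[\S5.8]{Ob} formulated the correspondence modulo
\textit{rational equivalence}. Pardon's argument does not reach this. It moves
curves in non-algebraic families over real simplicial complexes, and these
produce homologies, not rational equivalences. An algebraic analogue of his
formalism has been developed for $0$-cycles by Behrend \cite{Be26}.

\subsubsection{}
There is a second, related question. Behrend \cite{Be} showed that the virtual
class of a symmetric obstruction theory comes from a conic Lagrangian cycle, or
equivalently from a constructible function. Stable pair invariants of $X$ can
therefore be computed by cutting the moduli space into pieces. This underlies the
rationality theorem of \cite{Br}, and it gives the local invariants of a single
$1$-cycle which appear in \cite{MT}.

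The obstruction theory of stable maps is not symmetric, so Behrend's theorem does
not apply to it. We show that its conclusion nevertheless holds \textit{after
pushing forward to $Z$}, and we use this to answer the first question.

\subsubsection{}
The idea is as follows. Embed $Z$ in the projective space $W$ of Chow forms. A
covector to $W$ at a cycle $z$ can be lifted to a volume-preserving first-order
deformation of a neighbourhood of $z$ in $X$. Such a deformation obstructs a
stable map with cycle $z$, and we ask for this obstruction to lie in the intrinsic
normal cone. We prove that the covectors for which this happens form an
\textit{isotropic} subset of $T^*W$. This is an infinitesimal form of the
principle that curves on $X$ are critical points of an Abel--Jacobi functional
\cite{DT,Cl}. (A different appearance of Lagrangian cycles in Gromov--Witten
theory, in the evaluation spaces of log Calabi--Yau threefolds, is due to Parker
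\cite{Parker}.)

The virtual class then becomes the intersection of the zero section with an actual
algebraic cycle in $T^*W$. Equality of two cycles, unlike rational equivalence, is
a \textit{local} question. It can be checked in the analytic topology, and there
Pardon's theorem applies.

The volume form is essential to this argument. We prove nothing here about
threefolds with nontrivial canonical bundle, or about descendent insertions, and
so these cases of Oberdieck's conjecture are not settled by this paper.

\subsection{Main statements}

Throughout, $X$ is a smooth connected complex projective threefold with a nowhere
vanishing holomorphic $3$-form $\Omega$. We do not assume that $H^1(X,\cO_X)=0$.
Chow groups, homology and constructible functions have rational coefficients.

Fix $0\ne\beta\in H_2(X,\mathbb Z)$, and let $Z$ be the Chow variety of effective
$1$-cycles of class $\beta$. Let $\Mb_g$ be the moduli stack of stable maps
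$f:\Sigma\to X$ of class $\beta$ with $\chi(\cO_\Sigma)=1-g$. The domain may be
disconnected, but no connected component is contracted. Let $P_n$ be the moduli
space of stable pairs $\cO_X\to F$ of class $\beta$ with $\chi(F)=n$. We write
$\pi$ for the map from either space to $Z$.

Let $H$ be a $\Q$-vector space. We say that a series in $H((u))$ and a series in
$H((q))$ \emph{correspond} if they are the Laurent expansions of
\[
 \sum_{i=1}^k r_i(-e^{\sqrt{-1}\,u})\,h_i
 \qquad\text{and}\qquad
 \sum_{i=1}^k r_i(q)\,h_i
\]
for finitely many $h_i\in H$ and rational functions $r_i\in\Q(q)$.

\subsubsection{The correspondence in the Chow group}

\begin{thm}\label{thm:chow}
The series
\[
 \sum_g\pi_*[\Mb_g]^{\vir}\,u^{2g-2}
 \qquad\text{and}\qquad
 \sum_n\pi_*[P_n]^{\vir}\,q^n
\]
with coefficients in $A_0(Z)$ correspond.
\end{thm}

In particular, the Gromov--Witten cycles of all genera span a finite-dimensional
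subspace of $A_0(Z)$.

Let $\Mb_{g,r}$ be the corresponding stack with $r$ marked points. Let
$\mathbb F_i$ be the pullback to $P_n\times X^r$ of the universal sheaf on the
$i$th factor $P_n\times X$. Projecting the next statement to $X^r$ gives the primary
case of Oberdieck's conjecture for $X$.

\begin{cor}\label{cor:marked}
For every $r\ge0$, the series
\[
 \begin{gathered}
 \sum_g(\pi\times\mathrm{ev})_*[\Mb_{g,r}]^{\vir}\,u^{2g-2},\\
 \sum_n(\pi\times\mathrm{id})_*
 \Bigl(\prod_{i=1}^r\ch_2(\mathbb F_i)\cap([P_n]^{\vir}\times[X^r])\Bigr)q^n
 \end{gathered}
\]
with coefficients in $A_r(Z\times X^r)$ correspond.
\end{cor}

\subsubsection{Characteristic cycles}

Let $M$ be one of the spaces $\Mb_g$ or $P_n$. In Section~\ref{sec:cycle} we
construct from the obstruction theory of $M$ a conic Lagrangian cycle $\fL(M)$ in
$T^*W$, lying over $Z$. Theorem~\ref{thm:chow} is deduced from the following
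identity, in which no equivalence relation is involved.

\begin{thm}\label{thm:cycles}
\begin{enumerate}
\item[(i)] The intersection of $\fL(M)$ with the zero section is
$\pi_*[M]^{\vir}\in A_0(Z)$.
\item[(ii)] The series $\sum_g\fL(\Mb_g)\,u^{2g-2}$ and $\sum_n\fL(P_n)\,q^n$, with
coefficients in the group of algebraic cycles on $T^*W$, correspond.
\end{enumerate}
\end{thm}

\subsubsection{A Behrend function for stable maps}

Let $\nu_g$ be the constructible function on $Z$ whose characteristic cycle is
$\fL(\Mb_g)$, and let $\nu_{P_n}$ be the Behrend function of $P_n$.

\begin{thm}\label{thm:function}
\begin{enumerate}
\item[(i)] The class $\pi_*[\Mb_g]^{\vir}$ is the zero-dimensional
Chern--Schwartz--MacPherson class of $\nu_g$. In particular,
$\deg[\Mb_g]^{\vir}=\chi(Z,\nu_g)$.
\item[(ii)] For every cycle $z\in Z$, the series
\[
 \sum_g\nu_g(z)\,u^{2g-2}
 \qquad\text{and}\qquad
 \sum_n\chi\bigl(\pi^{-1}(z),\nu_{P_n}\bigr)\,q^n
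\]
correspond.
\end{enumerate}
\end{thm}

No condition is imposed on $z$: it may be singular, disconnected or non-reduced.
Part (ii) shows that $\nu_g$ does not depend on the projective embedding used to
define it.

\section{Background material}\label{sec:background}

We recall here Chow forms, Lagrangian cycles and obstruction cones. We then discuss
moduli spaces in families and state Pardon's theorem. From now on $M$ denotes one
of the spaces $\Mb_g$, $P_n$.

\subsection{Chow forms}

Fix an embedding of $X$ in a projective space, and let $d$ be the degree of $\beta$.
Let $W$ be the projective space of sections of $\cO(d)$ on the Grassmannian of
pencils of hyperplanes, and put $b=\dim W$. A point of $W$ is a polynomial
$w(H_0,H_1)$ in two linear forms, up to a scalar, and it satisfies
$w(H_1,H_0)=(-1)^dw(H_0,H_1)$.

The variety $Z$ is the closed subvariety of $W$ consisting of the Chow forms of
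cycles of class $\beta$ on $X$. The Chow form $w$ of $z$ vanishes at $(H_0,H_1)$
exactly when $\{H_0=H_1=0\}$ meets the support $|z|$. If
$w(H_0,H_1)w(H_0,H_2)\ne0$, then
\begin{equation}\label{e:norm}
 \frac{w(H_0,H_1)}{w(H_0,H_2)}=\prod_{p\in z\cdot\{H_0=0\}}\frac{H_1}{H_2}(p),
\end{equation}
where the points are counted with multiplicity.

A family of objects of $M$ determines a perfect complex $\cF$ with proper support.
It is the sheaf $F$ for stable pairs, and $\mathbf Rf_*\cO_\Sigma$ for stable maps.
The determinant construction \cite{KM} applied to $\cF$ gives a morphism
$\pi:M\to W$ with image in $Z$. For an open $U\subseteq X$ we write $M_U\subseteq M$
for the open substack of objects supported in $U$.

\subsection{Lagrangian cycles}\label{ss:lagrangian}

We call a closed conic subset of $T^*W$ \emph{isotropic} if the Liouville $1$-form
vanishes on the smooth locus of each of its components. Such a subset has dimension
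at most $b$. Its $b$-dimensional components are conormal varieties $T^*_SW$ of
subvarieties $S\subseteq W$.

The rule $\Ch(\mathrm{Eu}_S)=(-1)^{\dim S}[T^*_SW]$ defines an isomorphism from
constructible functions on $Z$ to conic Lagrangian cycles lying over $Z$. Here
$\mathrm{Eu}_S$ is the local Euler obstruction. The intersection
$0^!\Ch(\varphi)\in A_0(Z)$ with the zero section is the zero-dimensional
Chern--Schwartz--MacPherson class of $\varphi$, and its degree is $\chi(Z,\varphi)$.
See \cite{Ken} and \cite[\S4.1]{Be}.

Let $p:V\to W$ be a proper morphism of smooth varieties. Then $\Ch(p_*\varphi)$ is
obtained from $\Ch(\varphi)$ by refined pullback along $p^*T^*W\to T^*V$, followed
by pushforward to $T^*W$ \cite[\S9.4]{KS}.

\subsection{Obstruction cones}\label{ss:cones}

The stack $M$ has a perfect obstruction theory of virtual dimension zero, with a
global resolution by vector bundles \cite{BF,PT}. Let $\fE$ be the associated
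vector bundle stack, $\fc\subset\fE$ the intrinsic normal cone, and $\Ob$ the
obstruction sheaf.

Let $G\to\Ob$ be a surjection from a vector bundle. Locally it lifts to a smooth
morphism $G\to\fE$, and the inverse images of $\fc$ glue to a closed cone
$C_G\subset G$, independent of the lifts. This cone has pure dimension $\rk G$, and
\[
 [M]^{\vir}=0_G^![C_G].
\]
See \cite[\S2.1]{Be}. Whether a vector of $G|_x$ lies in $C_G$ depends only on its
image in $\Ob|_x$. If it does, we say that this image \emph{lies in the cone}.

If $G'\subset G$ is a subbundle which also surjects onto $\Ob$, then both cones are
locally smooth pullbacks of $\fc$. Hence the Gysin pullback of $[C_G]$ to $G'$ is
$[C_{G'}]$.

\subsection{Families of threefolds}\label{ss:families}

Let $U\subseteq X$ be open. A class $\kappa\in H^1(U,T_X)$ defines a section
\[
 \ob(\kappa)\in H^0(M_U,\Ob).
\]
At a stable map $f$ it is the image of $f^*\kappa\in H^1(\Sigma,f^*T_X)$. At a
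stable pair with complex $I^\bullet=[\cO_X\to F]$ it is the trace-free part of the
contraction $\kappa\lrcorner\At(I^\bullet)$ with the Atiyah class. The latter makes
sense for $\kappa$ defined only on $U$, because
$\mathbf R\mathcal Hom(I^\bullet,I^\bullet)_0$ is supported on the curve.

Let $T=\C^A$ have coordinates $t_a$, $a\in A$. Let $B$ be either the first-order
neighbourhood $\Delta$ of $0\in T$, or an analytic neighbourhood of $0$. Let
$Y\to B$ be a smooth separated family of threefolds with central fibre $U$ and
Kodaira--Spencer classes $\kappa_a$. The relative moduli space $\cM\to B$ has a
relative perfect obstruction theory extending that of $M_U$. We again write $\fE$
for its vector bundle stack.

Take an \'etale chart in which $\cM$ is closed in $V\times B$, with $V$ smooth. Let
$I$ be its ideal. For $f\in I$ put $f_0=f|_{t=0}$; these functions generate the
ideal $I_0$ of $M$ in $V$. For $v\in T$, the functional $f\mapsto\partial_vf|_{t=0}$
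is a section over $M$ of the normal sheaf of $\cM$ in $V\times B$. These sections
define a morphism $M_U\times T\to\fE$. Up to a universal sign, the induced map to
$\Ob$ is $v\mapsto\sum v_a\ob(\kappa_a)$. This is the usual compatibility of
obstruction classes with Kodaira--Spencer classes; see \cite[Ch.~III]{Il} for maps
and \cite{HT} for complexes.

Consequently $\sum v_a\ob(\kappa_a)(x)$ lies in the cone if and only if there is a
point $c$ of the normal cone $C_{M/V}$, over $x$, such that
\begin{equation}\label{e:criterion}
 c(f_0)+\partial_vf(x,0)=0\qquad\text{for all }f\in I.
\end{equation}
The point $c$ is determined by \eqref{e:criterion}.

We also use virtual pullbacks \cite{Man}. Let $\cN\to D$ be a morphism of
Deligne--Mumford type to a pure-dimensional stack, and let its intrinsic normal cone
be embedded in a vector bundle stack. The virtual pullback of $[D]$ is the
intersection of this cone with the zero section. It commutes with smooth base change
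and with Gysin maps of regular embeddings. In the analytic category the same
construction is made in Borel--Moore homology; see \cite{Khan} for the
sheaf-theoretic formalism and \cite{Pardon} for the analytic setting.

\subsection{Pardon's theorem}

Let $Y\to B$ be a holomorphic submersion of Hausdorff complex manifolds, of relative
dimension three, with $c_1(T_{Y/B})=0$. Let $\cZ(Y/B)$ be the analytic space of
compact $1$-cycles in its fibres \cite{Barlet}. For fixed $g$ or $n$, the relative
moduli space $\cM$ has a proper map $\pi:\cM\to\cZ(Y/B)$. It has a virtual class
$[\cM]^{\vir}\in H^{\BM}_{2\dim B}(\cM)$, the virtual pullback of $[B]$.

We take these analytic moduli spaces and their obstruction theories as they are used
in \cite[\S3.4]{Pardon}; see also Remark~1.8 there. The following is the case of
Chern number zero of \cite[Theorem~1.7]{Pardon}.

\begin{thm}[Pardon]\label{thm:pardon}
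For every $\gamma\in H_c^{2\dim B}(\cZ(Y/B))$, the two generating series of the
numbers $\langle\pi_*[\cM]^{\vir},\gamma\rangle$ correspond. Here stable maps are
weighted by $u^{2g-2}$ and stable pairs by $q^n$.
\end{thm}

\section{Covectors and deformations}\label{sec:covectors}

Let $a=(H_0,H_1,H_2)$ be a triple of linear forms, none vanishing identically on
$X$. Put
\[
 \begin{gathered}
 e_a=w(H_0,H_1)\,w(H_0,H_2)\in H^0(W,\cO(2)),\qquad W_a=\{e_a\ne0\},\\
 \alpha_a=\dlog\frac{w(H_0,H_1)}{w(H_0,H_2)}\in H^0(W_a,\Omega^1_W).
 \end{gathered}
\]

\begin{lem}\label{lem:span}
For every $w\in W$, the covectors $\alpha_a$ with $w\in W_a$ span $T_w^*W$.
\end{lem}

\begin{proof}
The pairs $(H,K)$ with $w(H,K)\ne0$ are Zariski dense. So the linear forms on $W$
given by evaluation at general such pairs span $H^0(W,\cO(1))$, and the logarithmic
differentials of their ratios span $T^*_wW$. For two such pairs and a general $L$,
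\[
 \frac{w(H,K)}{w(H',K')}=
 \frac{w(H,K)}{w(H,L)}\cdot\frac{w(L,H)}{w(L,H')}\cdot\frac{w(H',L)}{w(H',K')},
\]
and no factor has a zero or pole at $w$.
\end{proof}

Let $U_a\subset X$ be the union of the open sets $\{H_0\ne0\}$ and $\{H_1H_2\ne0\}$.
Then $\pi^{-1}(W_a)=M_{U_a}$. On the intersection of the two open sets consider the
\textit{closed} form
\[
 \theta_a=\dlog(H_0/H_2)\wedge\dlog(H_1/H_2).
\]
It is a \v Cech cocycle, and defines a class $\theta_a\in H^1(U_a,\Omega^2_X)$.
Contraction with $\Omega$ identifies $T_X$ with $\Omega^2_X$. Let
$\kappa_a\in H^1(U_a,T_X)$ be the class corresponding to $\theta_a$, and put
$o_a=\ob(\kappa_a)$.

To relate $\theta_a$ to $\alpha_a$, we integrate over the curve. We need to do so over
non-reduced bases. Let $Q$ be an affine scheme of finite type, let $p:\cU\to Q$ be
smooth and separated of relative dimension three, and let $\cF$ be a perfect complex on
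$\cU$ whose support $K$ is proper over $Q$. The Atiyah class gives
\[
 \ch_2(\cF)=\tfrac12\tr\At(\cF)^2\in H^2_K(\cU,\Omega^2_{\cU}),
\]
compatibly with pullback \cite{AL,BuF}. Here differentials are taken over $\C$. Define
\begin{equation}\label{e:integral}
 \int_{\cF}:H^1(\cU,\Omega^{j+1}_{\cU})\longrightarrow H^0(Q,\Omega^j_Q)
\end{equation}
as follows. Multiply by $\ch_2(\cF)$, project $\Omega_{\cU}^{j+3}$ to
$p^*\Omega^j_Q\otimes\Omega^3_{\cU/Q}$, and apply the trace map of Grothendieck
duality. The trace $H^3_K(\cU,p^*\mathcal G\otimes\Omega^3_{\cU/Q})\to H^0(Q,\mathcal G)$
is natural in the coherent $\cO_Q$-module $\mathcal G$.

\begin{lem}\label{lem:residue}
Let $R$ be a smooth affine variety and $x:R\to M_{U_a}$ a morphism, with perfect complex
$\cF$ on $U_a\times R$. Up to a universal sign,
\[
 \int_{\cF}\theta_a=(\pi\circ x)^*\alpha_a\quad\text{in }H^0(R,\Omega^1_R).
\]
\end{lem}

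\begin{proof}
We may shrink $R$. The support of $\cF$ has codimension two, so $\ch_2(\cF)$ is the class
of its cycle $\sum m_iK_i$. We may assume that the normalisation $\Sigma_i$ of $K_i$ is a
smooth family of curves over $R$. The left side is then $\sum m_i$ times the trace of
$\theta_a|_{\Sigma_i}\in H^1(\Sigma_i,\Omega^2_{\Sigma_i})$.

No curve in a fibre lies in $\{H_0=0\}$, since it would then meet $\{H_0=H_1=0\}$. So the
trace of the cocycle $\theta_a$ is the sum of its residues along the divisor
$\{H_0=0\}$, on which $H_1/H_2$ is invertible. The residue is $\dlog(H_1/H_2)$, counted
with the multiplicity of that divisor. The sum is the logarithmic differential of the right
side of \eqref{e:norm}.
\end{proof}

\section{Isotropy}\label{sec:isotropy}

This section contains the main geometric input. The argument is the same for maps and for
pairs.

\begin{prop}\label{prop:isotropy}
Let $A$ be a finite set of triples and put $U=\bigcap_{a\in A}U_a$. Let $R$ be a smooth
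variety, $x:R\to M_U$ a morphism, and $v_a$ regular functions on $R$. Suppose that
$\sum_av_a(r)\,o_a(x(r))$ lies in the cone for every $r\in R$. Then
\[
 \sum_{a\in A}v_a\,(\pi\circ x)^*\alpha_a=0.
\]
\end{prop}

\begin{proof}
We may replace $R$ by any smooth variety which dominates it. Choose a finite affine cover
$\{U_i\}$ of $U$ refining the covers of all the $U_a$. Then $\theta_a$ is represented by
closed forms $\theta_{a,ij}$. Define vector fields $\xi_{a,ij}$ by
$\xi_{a,ij}\lrcorner\Omega=\theta_{a,ij}$. Gluing the $U_i\times\Delta$ by the automorphisms
\begin{equation}\label{e:gluing}
 1+\sum_at_a\xi_{a,ij}
\end{equation}
gives a deformation $Y\to\Delta$ of $U$ with Kodaira--Spencer classes $\kappa_a$. Let
$\cM\to\Delta$ be the relative moduli space.

\smallskip\noindent\emph{Step 1.}
We show that, after replacing $R$, there are an integer $m\ge1$ and a morphism
\[
 Q:=R\times\Spec\C[\tau]/(\tau^{m+1})\longrightarrow\cM
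\]
which extends $x$ and along which $t_a=\tau^mv_a$.

We may assume that $x$ lifts to an affine chart $\cM\subset V\times\Delta$ as in
\S\ref{ss:families}. By \eqref{e:criterion} there is a morphism $c:R\to C_{M/V}$ with
$c(f_0)=-\partial_vf$ for all $f\in I$. Let $\Xi$ be the closure of its image. Consider the
deformation to the normal cone,
\begin{equation}\label{e:DV}
 D_V=\Spec\cO_V[\mu,\mu^{-1}I_0].
\end{equation}
It is flat over the $\mu$-line, and its fibre at $\mu=0$ is $C_{M/V}$.

Choose a reduced irreducible component of $D_V$ containing $\Xi$. The function $\mu$ is not
identically zero on it. Take a resolution of this component on which the inverse image of
$\Xi$ is a divisor. Some component $\Gamma$ of this divisor dominates $\Xi$. Let $m\ge1$ be
the order of vanishing of $\mu$ along $\Gamma$. Replace $\Gamma$ by an \'etale cover of a
small smooth affine open subset. Its $m$th infinitesimal neighbourhood is then
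$\Gamma\times\Spec\C[\tau]/(\tau^{m+1})$, and we can choose $\tau$ so that $\mu=\tau^m$.

Now replace $R$ by a smooth affine variety mapping to $R\times_\Xi\Gamma$ and dominating $R$.
We obtain a morphism $Q\to D_V$ which extends $c$ and along which $\mu=\tau^m$. Compose it
with $D_V\to V$, and put $t_a=\tau^mv_a$. As $2m\ge m+1$, this defines a morphism
$Q\to V\times\Delta$. For $f\in I$ we have $f_0=\mu\cdot(f_0/\mu)$, so $f$ pulls back to
\[
 \tau^m\bigl(c(f_0)+\partial_vf\bigr)=0.
\]
Thus the morphism factors through $\cM$.

\smallskip\noindent\emph{Step 2.}
Put $\cU=Y\times_\Delta Q$. Its closed subscheme $\{\tau=0\}$ is $U\times R$. On $Q$ we have
$\tau^md\tau=0$ and
\begin{equation}\label{e:dt}
 dt_a=m\tau^{m-1}v_a\,d\tau+\tau^m\,dv_a.
\end{equation}
It follows that $\tau\,dt_a=0$ and $d\tau\wedge dt_a=0$. It also follows that $t_at_{a'}$,
$t_a\,dt_{a'}$ and $dt_a\wedge dt_{a'}$ vanish for all $a,a'$.

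By the first two identities, exterior multiplication by $dt_a$ factors through restriction to
$\{\tau=0\}$. It gives maps
\[
 dt_a\wedge:\Omega^j_{U\times R}\to\Omega^{j+1}_{\cU},\qquad
 dt_a\wedge:\Omega^j_R\to\Omega^{j+1}_Q.
\]
Let $\Omega_i$ be the pullback of $\Omega$ to the open subset $U_i\times Q$ of $\cU$. We
compare $\Omega_i$ and $\Omega_j$ using \eqref{e:gluing}. All terms of degree at least two in
$t$ and $dt$ vanish, so the difference is, up to sign,
\[
 \sum_a\bigl(t_a\,\mathrm{Lie}_{\xi_{a,ij}}\Omega+dt_a\wedge(\xi_{a,ij}\lrcorner\Omega)\bigr)
 =\sum_adt_a\wedge\theta_{a,ij}.
\]
Here we used $\mathrm{Lie}_{\xi_{a,ij}}\Omega=d\theta_{a,ij}=0$. Hence
\begin{equation}\label{e:coboundary}
 \sum_adt_a\wedge\theta_a=0\quad\text{in }H^1(\cU,\Omega^3_{\cU}).
\end{equation}

\smallskip\noindent\emph{Step 3.}
The morphism of Step~1 gives a perfect complex $\cF$ on $\cU$ with proper support. Apply
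$\int_{\cF}$ to \eqref{e:coboundary}. The product of $dt_a\wedge\theta_a$ with $\ch_2(\cF)$
depends only on the restriction of $\ch_2(\cF)$ to $U\times R$. By naturality of the trace and
Lemma~\ref{lem:residue}, we obtain
\[
 \sum_adt_a\wedge(\pi\circ x)^*\alpha_a=0\quad\text{in }H^0(Q,\Omega^2_Q).
\]
There is a direct sum decomposition
\[
 \Omega^2_Q=\bigl(\Omega^2_R\otimes\C[\tau]/(\tau^{m+1})\bigr)\oplus
 \bigl(d\tau\wedge\Omega^1_R\otimes\C[\tau]/(\tau^m)\bigr).
\]
By \eqref{e:dt}, the component of our identity in the second summand is
\[
 m\,\tau^{m-1}d\tau\wedge\sum_av_a(\pi\circ x)^*\alpha_a=0.
\]
This proves the proposition.
\end{proof}

\section{The characteristic cycle}\label{sec:cycle}

The section $o_a$ is not in general determined by the covector $\alpha_a$. We therefore work
with bundles which map both to $T^*W$ and to $\Ob$, and show that the choice does not matter.

\subsection{Test bundles}

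\begin{dfn}
Let $W'\subseteq W$ be Zariski open and put $M'=\pi^{-1}(W')$. A \emph{test bundle} over $W'$
is a vector bundle $\cT$ on $W'$, together with a surjection $\varpi:\cT\to T^*W'$ and a map
$o:\pi^*\cT\to\Ob|_{M'}$.
\end{dfn}

Direct sums and restrictions of test bundles are test bundles. Given $\cT$, choose a surjection
$G\to\Ob$ from a vector bundle. Then $G\oplus\pi^*\cT$ also surjects onto $\Ob$. Put
\begin{equation}\label{e:cT}
 C(\cT)=C_{G\oplus\pi^*\cT}\cap\pi^*\cT,\qquad
 c(\cT)=0_G^![C_{G\oplus\pi^*\cT}]\in A_{\rk\cT}(C(\cT)).
\end{equation}
Thus $C(\cT)$ consists of the vectors whose image under $o$ lies in the cone. The class
$c(\cT)$ does not depend on $G$: compare two choices with their direct sum, using the last
paragraph of \S\ref{ss:cones}. For the same reason, the Gysin pullback of $c(\cT\oplus\cT')$
to $\pi^*\cT$ is $c(\cT)$, and the Gysin pullback of $c(\cT)$ to the zero section is
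$[M']^{\vir}$.

We also write $\pi$ for the proper map $\pi^*\cT\to\cT$. Let $\Lambda(\cT)\subset T^*W'$ be the
closure of $\varpi(\pi(C(\cT)))$. It is conic and lies over $Z$. We call $\cT$ \emph{isotropic}
if $\Lambda(\cT)$ is.

\begin{lem}\label{lem:test}
Let $\cT$ be an isotropic test bundle over $W'$.
\begin{enumerate}
\item[(i)] There is a unique conic Lagrangian cycle $\fL_{\cT}$, supported on $\Lambda(\cT)$,
with $\pi_*c(\cT)=\varpi^*\fL_{\cT}$ in $A_{\rk\cT}(\varpi^{-1}\Lambda(\cT))$.
\item[(ii)] We have $0^!\fL_{\cT}=\pi_*[M']^{\vir}$ in $A_0(Z\cap W')$.
\item[(iii)] If $\cT'$ is a test bundle such that $\cT\oplus\cT'$ is isotropic, then $\cT'$ is
isotropic and $\fL_{\cT}=\fL_{\cT'}$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $\varpi$ is smooth, with fibres affine spaces of dimension $\rk\cT-b$. So
$\varpi^{-1}\Lambda(\cT)$ has dimension at most $\rk\cT$. Its Chow group in that dimension is
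freely generated by the inverse images of the $b$-dimensional components of $\Lambda(\cT)$. This
proves (i). Part (ii) follows on pulling back to the zero section of $\cT$, since Gysin maps
commute with proper pushforward.

For (iii), note that $\Lambda(\cT')\subseteq\Lambda(\cT\oplus\cT')$, and that a closed conic subset
of an isotropic set is isotropic \cite[\S8.3]{KS}. Pull the identity (i) for $\cT\oplus\cT'$ back to
the subbundle $\cT$. Both bundles are smooth over $T^*W'$, so we obtain
$\pi_*c(\cT)=\varpi^*\fL_{\cT\oplus\cT'}$. This is again an identity of top-dimensional cycles, on
$\varpi^{-1}\Lambda(\cT\oplus\cT')$. Hence $\fL_{\cT}=\fL_{\cT\oplus\cT'}$, and the same holds for
$\cT'$.
\end{proof}

\subsection{Construction of the cycle}

\begin{dfn}
A test bundle over $W'$ is \emph{standard} if it is a direct sum of line bundles $L$, each with a
triple $a$ for which the following hold.
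\begin{enumerate}
\item[(i)] Over $W'\cap W_a$, the maps $\varpi|_L$ and $o|_L$ are $s\alpha_a$ and $(\pi^*s)o_a$, for a
section $s$ of $L^\vee$.
\item[(ii)] Both maps vanish at all points lying over $W'\setminus W_a$.
\end{enumerate}
\end{dfn}

\begin{prop}\label{prop:standard}
Every standard test bundle is isotropic, and there is a standard test bundle over all of $W$.
\end{prop}

\begin{proof}
Let $\cT$ be standard. Each component of $\Lambda(\cT)$ is dominated by a smooth variety $R$ mapping
to $C(\cT)$. After shrinking $R$, we may assume that, for each triple $a$ occurring in $\cT$, the image
of $R$ in $W$ is either contained in $W_a$ or disjoint from it. Let $A$ be the set of triples of the
first kind. Then $\varpi$ and $o$ are given along $R$ by $\sum_{a\in A}v_a\alpha_a$ and
$\sum_{a\in A}v_ao_a$, for regular functions $v_a$. By Proposition~\ref{prop:isotropy}, the Liouville
form pulls back to zero on $R$.

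For existence, use Lemma~\ref{lem:span} to choose a finite set $A$ such that the $\alpha_a$ with
$a\in A$ and $w\in W_a$ span $T_w^*W$ for every $w$. For $k$ large, $e_a^k\alpha_a$ and
$(\pi^*e_a)^ko_a$ extend to sections of $\Omega_W^1(2k)$ on $W$ and of $\Ob\otimes\pi^*\cO(2k)$ on $M$.
Multiplying once more by $e_a$, we may assume that the extensions vanish at all points where $e_a$
does. They make $\cO(-2k)^{\oplus A}$ a standard test bundle.
\end{proof}

\begin{dfn}
The \emph{characteristic cycle} $\fL(M)$ is $\fL_{\cT}$, for any standard test bundle $\cT$ over $W$.
\end{dfn}

A direct sum of standard test bundles is standard. So Lemma~\ref{lem:test}(iii) shows that $\fL(M)$ is
well defined. It also shows that
\begin{equation}\label{e:local}
 \fL(M)|_{T^*W'}=\fL_{\cT}
\end{equation}
for every standard test bundle $\cT$ over any open $W'\subseteq W$.

\subsection{Stable pairs}

The next statement is used only for Theorem~\ref{thm:function}(ii).

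\begin{prop}\label{prop:behrend}
We have $\fL(P_n)=\Ch(\pi_*\nu_{P_n})$.
\end{prop}

\begin{proof}
Put $M=P_n$. Serre duality identifies $\Ob$ with $\Omega^1_M$. Embed $M$ in a smooth projective variety
$V$ over which $\pi$ extends to a morphism $p:V\to W$; for example, use the graph of $\pi$. Take
$G=T^*V|_M$. By \cite[\S4]{Be}, the cone $C_G\subset T^*V$ is Lagrangian and $[C_G]=\Ch(\nu_M)$.

Let $\cT_0=T^*W$, with $\varpi=\mathrm{id}$ and with $o$ the pullback of $1$-forms. Then $c(\cT_0)$ is the
refined pullback of $[C_G]$ along $p^*T^*W\to T^*V$. So $\pi_*c(\cT_0)=\Ch(\pi_*\nu_M)$ by
\S\ref{ss:lagrangian}. By Lemma~\ref{lem:test}(iii), it remains to show that $\cT\oplus\cT_0$ is isotropic
for a standard $\cT$.

Let $x:R\to M_{U_a}$ be a morphism from a smooth affine variety. A tangent vector to $R$ gives a class
$\delta\in\operatorname{Ext}^1(I^\bullet,I^\bullet)_0$. The value of the $1$-form $x^*o_a$ on this vector is
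\[
 \int_X\Omega\wedge\tr\bigl((\kappa_a\lrcorner\At(I^\bullet))\circ\delta\bigr)
 =\pm\int_X\theta_a\wedge\tr\bigl(\At(I^\bullet)\circ\delta\bigr).
\]
The traces are taken with supports in the curve. Up to sign, the last trace is the contraction of our tangent
vector with the second Chern character of the family of complexes $I^\bullet$. By additivity, this Chern
character is $-\ch_2(\cF)$. Lemma~\ref{lem:residue} thus gives
$x^*o_a=\epsilon\,(\pi\circ x)^*\alpha_a$, for a universal constant $\epsilon\ne0$. We rescale the
identification $\Ob\cong\Omega^1_M$ so that $\epsilon=1$. This does not change the cone $C_G$.

Now let a smooth variety $R$ map to $C(\cT\oplus\cT_0)$. After shrinking $R$ as in the proof of
Proposition~\ref{prop:standard}, the map is given by $x:R\to M$, functions $v_a$, and a covector field $v'$
along $\pi\circ x$. The element $\sum v_ao_a+\pi^*v'$ lies in the cone. It therefore lifts, locally on $R$, to
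a map $R\to C_G$, along which the Liouville form of $T^*V$ vanishes. This says that
\[
 \sum_av_a(\pi\circ x)^*\alpha_a+(\pi\circ x)^*v'=0,
\]
and the left side is the pullback of the Liouville form of $T^*W$.
\end{proof}

\section{Specialisation from analytic families}\label{sec:specialisation}

We now compute $\fL(M)$ locally, as the normal cone of the virtual cycle of an analytic family. The family
will be the same for all $g$ and $n$.

\subsection{A specialisation lemma}

Let $B$ be an analytic neighbourhood of $0\in T=\C^A$. Let $Y\to B$ be a family as in \S\ref{ss:families},
whose central fibre is an analytic open subset $N\subset X$, with Kodaira--Spencer classes $\kappa_a$. The
sections $\ob(\kappa_a)$ define a map $T\otimes\cO\to\Ob$ on $M_N$. We define $C(T)\subset M_N\times T$ and
$c(T)$ by \eqref{e:cT}. Put
\[
 \widetilde{\cM}=\{(y,\mu,v)\in\cM\times\C\times T:\ t(y)=\mu v\}.
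\]
Its part over $\mu\ne0$ is $\cM\times\C^*$, and its fibre over $\mu=0$ is $M_N\times T$. The following
construction is a variant of the double deformation space of \cite{KKP}.

\begin{lem}\label{lem:specialisation}
There are a closed substack $\cN\subseteq\widetilde{\cM}$ and a class $[\cN]\in H^{\BM}_{2|A|+2}(\cN)$ with
the following properties.
\begin{enumerate}
\item[(i)] Over $\mu\ne0$ we have $\cN=\cM\times\C^*$ and $[\cN]=[\cM]^{\vir}\times[\C^*]$.
\item[(ii)] The fibre of $\cN$ over $\mu=0$ is $C(T)$, and the intersection of $[\cN]$ with the divisor
$\mu=0$ is $c(T)$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1.}
Let $D$ be the deformation of a point to the intrinsic normal cone of $M$
\cite[\S5.1]{Kresch}, \cite[\S2]{Man}. It is flat over the $\mu$-line, its part over $\mu\ne0$ is $\C^*$,
and its fibre over $0$ is $\fc$. For an \'etale chart $M\subset V$, the space $D_V$ of \eqref{e:DV} is a
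smooth chart of $D$. The relative tangent bundle of $D_V\to D$ is the pullback of $T_V$, a vector field
$\partial$ on $V$ acting as $\mu\partial$.

Take a chart $\cM\subset V\times B$ with ideal $I$. For $f\in I$, the function
\begin{equation}\label{e:divided}
 \frac{f(x,\mu v)}{\mu}=\frac{f_0(x)}{\mu}+\partial_vf(x,0)+O(\mu)
\end{equation}
is holomorphic on the open part of $D_V\times T$ where $\mu v\in B$. Let $J$ be the ideal generated by these
functions, and $\cN_V$ its zero locus. On $\cN_V$ every $f(x,\mu v)$ vanishes, and \eqref{e:divided} expresses
the generators $f_0/\mu$ of $\cO_{D_V}$ as functions of $(x,\mu,v)$. So $\cN_V$ is a closed subspace of the
chart of $\widetilde{\cM}$.

A morphism of charts has the form $(x',t)\mapsto(\phi(x',t),t)$. The substitution $x=\phi(x',\mu v)$ gives a
morphism $D_{V'}\times T\to D_V\times T$ over $D\times T$, which is compatible with the functions
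\eqref{e:divided}. Therefore the $\cN_V$ glue to a closed substack $\cN\subseteq\widetilde{\cM}$, with a
morphism $\cN\to D\times T$.

\smallskip\noindent\emph{Step 2.}
The rule $f\mapsto f(x,\mu v)/\mu$ defines a surjection $(I/I^2)|_{\cN_V}\to J/J^2$. It intertwines the
derivatives along $T_V$, because $(\mu\partial)(f/\mu)=\partial f$, and it is compatible with morphisms of
charts. It thus embeds the intrinsic normal sheaf of $\cN\to D\times T$ in the pullback of the intrinsic normal
sheaf of $\cM\to B$, and hence in $\fE|_{\cN}$. Let $[\cN]$ be the resulting virtual pullback of $[D\times T]$.
It has complex dimension $|A|+1$.

\smallskip\noindent\emph{Step 3.}
Over $\mu\ne0$, the morphism $\cN\to D\times T$ is the base change of $\cM\to B$ along the smooth map
$(\mu,v)\mapsto\mu v$. The embedding of Step~2 is the original one, up to a rescaling which preserves the cone.
This proves (i).

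Virtual pullback commutes with intersection with the divisor $\mu=0$, and $D$ is flat. So this intersection is the
virtual pullback of $[\fc\times T]$. By \eqref{e:divided}, the fibre of $\cN$ over $\mu=0$ is defined by the
equations \eqref{e:criterion}. In other words, it is the inverse image of the zero section under the morphism
\[
 \fc\times T\longrightarrow\fE,\qquad(c,v)\longmapsto c+\partial_v,
\]
and the virtual pullback is the refined Gysin map of the zero section. Choose a global presentation $G\to\fE$.
The base change of $\fc\times T$ along it is $C_{G\oplus T}$, up to changes of sign which preserve the cones. The
Gysin map becomes $0_G^!$, and this proves (ii).
\end{proof}

\subsection{The local formula}

\begin{prop}\label{prop:local}
Every $z_0\in Z$ has an analytic neighbourhood $Z^\circ\subset Z$ with the following property. There are finitely
many conic analytic cycles $C_j$ of dimension $b$ in $T^*W|_{Z^\circ}$, independent of $M$, and numbers
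$n_j(M)\in\Q$, such that
\[
 \fL(M)|_{Z^\circ}=\sum_jn_j(M)\,C_j
\]
for every $M$. For each $j$, the series $\sum_gn_j(\Mb_g)u^{2g-2}$ and $\sum_nn_j(P_n)q^n$ correspond.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:span}, choose a set $A$ of $b$ triples such that the $\alpha_a$ form a frame of $T^*W$ over a
Zariski neighbourhood $W'\subseteq\bigcap W_a$ of $z_0$. Put $T=\C^A$. Then $\cT=T\otimes\cO_{W'}$ is a standard
test bundle for every $M$, and $\varpi$ identifies $W'\times T$ with $T^*W'$. By \eqref{e:local},
\begin{equation}\label{e:frame}
 \fL(M)|_{T^*W'}=\pi_*c(\cT),
\end{equation}
and the set $\Lambda(\cT)$ has dimension at most $b$.

\smallskip\noindent\emph{Step 1.}
We integrate the classes $\kappa_a$ to an analytic family by regluing, as in \cite{Pardon}. Choose linear forms
$L_0,L_1$ with no common zero on $|z_0|$, and put $\lambda=L_0/L_1$. In the affine variety $X\cap\{L_1\ne0\}$,
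the curve $|z_0|$ and the complement of $\bigcap U_a$ are disjoint closed subsets. So $|z_0|\cap\{L_1\ne0\}$ has
an affine open neighbourhood $U_0\subseteq\bigcap U_a$. Choose $U_1$ in the same way for $|z_0|\cap\{L_0\ne0\}$.
On $U_0\cup U_1$, the class $\kappa_a$ is represented by a vector field $\xi_a$ on $U_0\cap U_1$.

Let $N$ be a small analytic neighbourhood of $|z_0|$. We may assume that $\lambda$ defines a map from
$\overline N$ to $\mathbb P^1$, and that
\[
 \overline N\cap\{|\lambda|\le3\}\subset U_0,\qquad
 \overline N\cap\{|\lambda|\ge1\}\subset U_1.
\]
Choose a smooth function $\rho$ of $|\lambda|$, equal to $0$ for $|\lambda|\le3/2$ and to $1$ for $|\lambda|\ge2$.
For $x\in N$ with $|\lambda(x)|<3$, let $\psi_t(x)$ be the image of $x$ under the flow of $\sum t_a\xi_a$ for time
$\rho(x)$; this is $x$ itself where $\rho$ vanishes. If $B$ is a small ball around $0\in T$, then
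$(x,t)\mapsto(\psi_t(x),t)$ is a local diffeomorphism to $X\times B$. It is holomorphic where $2<|\lambda|<3$.

Give $Y=N\times B$ the complex structure pulled back by this map where $|\lambda|<3$, and the product structure where
$|\lambda|>2$. Then $Y\to B$ is a holomorphic submersion with central fibre $N$. Its Kodaira--Spencer classes are the
$\kappa_a$, up to a common sign which we absorb in $t$. Moreover $c_1(T_{Y/B})=0$, since $Y$ retracts onto $N$.

\smallskip\noindent\emph{Step 2.}
Choose an open neighbourhood $\cZ$ of $z_0$ in $\cZ(Y/B)$ which has finitely many irreducible components $\cZ_j$, all
containing $z_0$. Take it so small that its fibre $Z^\circ$ over $t=0$ is an open subset of $Z\cap W'$. We restrict all
moduli spaces to $\cZ$. We claim that $\dim\cZ_j\le b$.

Put
\[
 \widetilde{\cZ}=\{(z,\mu,v)\in\cZ\times\C\times T:\ t(z)=\mu v\}.
\]
Its part over $\mu\ne0$ is $\cZ\times\C^*$, and its fibre over $\mu=0$ is $Z^\circ\times T=T^*W|_{Z^\circ}$. Let
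$\widetilde{\cZ}_j$ be the closure of $\cZ_j\times\C^*$. Its fibre over $\mu=0$ contains $(z_0,0)$, and so is nonempty
of pure dimension $\dim\cZ_j$.

Every effective cycle is the image of a stable map from a disjoint union of smooth curves. For each $g$, the image in $\cZ$
of the space $\cM$ of genus $g$ stable maps is closed and analytic, by properness. By Baire's theorem one of these images
contains $\cZ_j$. Let $\cN$ be given by Lemma~\ref{lem:specialisation} for this $\cM$. The map $\cN\to\widetilde{\cZ}$ is
proper, and its image contains $\cZ_j\times\C^*$. Hence the image contains $\widetilde{\cZ}_j$. By
Lemma~\ref{lem:specialisation}(ii), the fibre of $\widetilde{\cZ}_j$ over $\mu=0$ is contained in $\Lambda(\cT)$. This proves
the claim.

\smallskip\noindent\emph{Step 3.}
Now let $M$ be arbitrary, and let $\cM$ be the corresponding relative moduli space. By Step~2, the group $H^{\BM}_{2b}(\cZ)$
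has as basis the classes of the $b$-dimensional components. From now on $j$ runs over these. Write
\[
 \pi_*[\cM]^{\vir}=\sum_jn_j(M)[\cZ_j].
\]
The number $n_j(M)$ is the pairing with the compactly supported class dual to a smooth point of $\cZ$ lying on $\cZ_j$. So the
generating series of the $n_j$ correspond, by Theorem~\ref{thm:pardon}.

Let $C_j$ be the divisor of $\mu$ on $\widetilde{\cZ}_j$. It is a conic cycle of dimension $b$ in $T^*W|_{Z^\circ}$, and it
does not depend on $M$. Consider the closed analytic subset
\[
 \Theta=\pi(\cN)\cup\bigcup_j\widetilde{\cZ}_j\subseteq\widetilde{\cZ}.
\]
It has dimension at most $b+1$, and its fibre over $\mu=0$ has dimension at most $b$. A class in $H^{\BM}_{2b+2}(\Theta)$ is
therefore determined by its restriction to $\mu\ne0$. Lemma~\ref{lem:specialisation}(i) then gives
\[
 \pi_*[\cN]=\sum_jn_j(M)[\widetilde{\cZ}_j].
\]
Intersect with $\mu=0$. By Lemma~\ref{lem:specialisation}(ii), we obtain $\pi_*c(\cT)=\sum_jn_j(M)C_j$ in the degree $2b$
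Borel--Moore homology of the fibre of $\Theta$. That fibre has dimension at most $b$, so this is an equality of cycles. We
conclude by \eqref{e:frame}.
\end{proof}

\section{Proofs of the main statements}

\begin{proof}[Proof of Theorem~\ref{thm:cycles}]
Part (i) is Lemma~\ref{lem:test}(ii), applied to a standard test bundle over $W$.

For (ii), cover the compact space $Z$ by finitely many open sets, each relatively compact in a neighbourhood $Z^\circ$ given by
Proposition~\ref{prop:local}. The cycles $C_j$ are conic, so only finitely many of their irreducible components meet the fibres over
such a relatively compact set. We obtain a finite collection of irreducible analytic sets of dimension $b$.

Suppose that $T^*_SW$ occurs in $\fL(M)$ for some $M$. Then it contains a member $C$ of this collection, and is the Zariski closure of
$C$. So only finitely many conormal varieties occur as $g$ and $n$ vary. The coefficient of $T^*_SW$ in $\fL(M)$ is
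\[
 \sum_jn_j(M)\operatorname{mult}_C(C_j),
\]
where the multiplicities do not depend on $M$. By Proposition~\ref{prop:local}, the two generating series of this coefficient correspond.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chow}]
Linear maps take corresponding series to corresponding series. Apply $0^!$ to Theorem~\ref{thm:cycles}(ii), and use part (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:function}]
Part (i) follows from Theorem~\ref{thm:cycles}(i) and \S\ref{ss:lagrangian}. For (ii), apply $\Ch^{-1}$ to Theorem~\ref{thm:cycles}(ii)
and evaluate at $z$. By Proposition~\ref{prop:behrend}, the value of $\Ch^{-1}\fL(P_n)$ at $z$ is $\chi(\pi^{-1}(z),\nu_{P_n})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:marked}]
For $z\in Z$, let $\Phi(z)$ be the $r$-cycle $\{z\}\times z\times\dots\times z$ on $Z\times X^r$. A morphism from a smooth projective curve
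to $Z$ is induced by a family of $1$-cycles over that curve \cite[\S I.3]{Kollar}. The $r$-fold fibre product of the family has fibres
$z\times\dots\times z$. Hence $\Phi$ respects rational equivalence, and defines a linear map $A_0(Z)\to A_r(Z\times X^r)$.

The forgetful map $\Mb_{g,r}\to\Mb_g$ is flat, and $[\Mb_{g,r}]^{\vir}$ is the pullback of $[\Mb_g]^{\vir}$. The fibre over $f:\Sigma\to X$ maps
to $\Sigma^r$, isomorphically over the configurations of distinct smooth points. So it pushes forward to $\Phi(f_*[\Sigma])$. For a stable pair,
$\ch_2(F)$ is the class of the cycle of $F$. Thus the two series in the corollary are the images under $\Phi$ of the two series in
Theorem~\ref{thm:chow}.
\end{proof}

\end{document}
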